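\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Nt}{\mathcal{N}}
\newcommand{\Tt}{\mathcal{T}}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Galbs and the halo conjecture]{The galb of weak $L_1$ and a counterexample to the halo conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

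\begin{abstract}
The halo conjecture asserts that a homothety invariant density basis in $\RR^d$ with halo function $\phi$ differentiates the integrals of all functions in $\phi(L)$. We disprove it in every dimension. The obstruction is the galb of $L_{1,\infty}$, which we realize geometrically by attaching small sets to random sets of Cantor type. For halo functions dominated by $u\log^\kappa(eu)$, $\kappa\ge1$, the construction shows that the class $L\log^\kappa L\log\log\log L$ of Sj\"olin and Soria is optimal. For halo functions dominated by $u^p$, $p>1$, it shows that $L_{p,1}$ is optimal in the Lorentz scale.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Let $\BB$ be a family of bounded open subsets of $\RR^d$ which is invariant under translations and dilations, and let $M_\BB$ be its maximal operator. By a theorem of Busemann and Feller \cite{BF}, the Lebesgue density theorem holds for $\BB$ exactly when the \emph{halo function}
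\[
\phi_\BB(u)=\sup_{0<|A|<\infty}\frac{|\{M_\BB\chi_A>1/u\}|}{|A|},\quad u>1,
\]
is finite. For cubes it grows like $u$, and cubes differentiate $L_1$. For rectangles with sides parallel to the axes it grows like $u\log^{d-1}u$, and these differentiate $L\log^{d-1}L$ \cite{JMZ}. The \emph{halo conjecture} predicts that this is the general rule: if $\phi_\BB$ is finite, then $\BB$ differentiates $\phi_\BB(L)$. It is the subject of a chapter of de Guzm\'an's 1975 monograph \cite{Guzman}; see \cite{BH,HS} for later work on halo functions.

Hayes \cite{Hayes} and de Guzm\'an \cite{Guzman} obtained differentiation for classes somewhat smaller than $\phi_\BB(L)$, and Moriy\'on settled the case $\phi_\BB(u)\le Cu$ in an appendix to \cite{Guzman}. When $\phi_\BB(u)\le Cu\log^\kappa(eu)$, Soria \cite{Soria} reached $L\log^\kappa L\log\log L$. Sj\"olin and Soria \cite{SS}, building on Antonov's work on Fourier series \cite{Antonov}, improved this to
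\begin{equation}\label{eq:SS}
L\log^\kappa L\,\log\log\log L .
\end{equation}
We know of no improvement of \eqref{eq:SS} among Orlicz classes, and of no earlier counterexample to the conjecture.

The last factor in \eqref{eq:SS} comes from a lack of local convexity. One splits a function into bounded pieces and adds up their maximal functions in $L_{1,\infty}$. The coefficient sequences allowed in such a sum form the \emph{galb} of the space, in the sense of Turpin \cite{Turpin}, and the galb of $L_{1,\infty}$ is $\ell\log\ell$ rather than $\ell_1$ \cite{SW,Sjogren}. The same fact underlies the space introduced by Arias-de-Reyna in \cite{Arias}.

Ansorena and Bello \cite{AB} built a theory of integration on the principle that the right functions to integrate are the series of elementary pieces whose coefficients fit the galb of the target space. They derived a differentiation theorem by summing maximal functions in $L_{1,\infty}$. We use none of their theorems, but we follow that principle, and we show that for the halo problem it gives the true answer. That is, the series which witness that $L_{1,\infty}$ is not locally convex can be reproduced by averages over a homothety invariant basis.

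Let $\phi$ be a doubling function such that $\phi(u)/(u\log u)$ is eventually non-decreasing. In every dimension $d\ge1$ we construct a homothety invariant basis $\BB$ with $\phi_\BB\le C\phi$, and a function in $\phi(L)$ whose upper derivative is infinite almost everywhere on the unit cube (Theorem~\ref{thm:main}). If $\phi(u)=u\log^\kappa(eu)$, the same happens in every Orlicz class given by a function which is $o(u\log^\kappa u\log\log\log u)$, so \eqref{eq:SS} is sharp. If $\phi(u)=u^p$, it happens in $\bigcap_{q>1}L_{p,q}$, whereas $L_{p,1}$ is always differentiated. Our sets are not convex, and the conjecture for bases of convex sets is not decided here.

Each set of the basis is the union of a large part, the \emph{body}, and a very small one, the \emph{satellite}. The satellites encode a badly behaved series in $L_{1,\infty}$. The difficulty is to control all translates and dilates at once, and for this the bodies are obtained by removing random holes at widely separated scales. Several known ideas enter. Random Cantor sets were used by \L aba and Pramanik \cite{LP} to prove centered differentiation theorems; here every point of a set may serve as its base point, so we need covering estimates instead. These rest on Lyons' comparison between percolation and capacity on trees \cite{Lyons}, which we prove by the first-hit argument of \cite{BPP}. Percolation was applied to Kakeya sets by Bateman and Katz \cite{BK}. The selection of a subfamily with exponentially integrable overlap goes back to C\'ordoba and Fefferman \cite{CF}.

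Section~\ref{sec:term} fixes the notation. Section~\ref{sec:galb} recalls how the known positive results follow from galbs. Section~\ref{sec:random} provides the random sets, and Section~\ref{sec:basis} defines the basis. Its halo function is estimated in Sections~\ref{sec:bodies} and~\ref{sec:sat}. Section~\ref{sec:main} contains the counterexamples.

\section{Terminology}\label{sec:term}
\noindent
A \emph{homothety} is a map $h(y)=z_h+r_hy$ on $\RR^d$ with $r_h>0$. A \emph{basis} is a nonempty family $\BB$ of nonempty bounded open sets which is invariant under homotheties. We write $\av_Ef=|E|^{-1}\int_Ef$ and
\[
M_\BB f(y)=\sup\{\av_E|f|\colon y\in E\in\BB\}.
\]
The basis \emph{differentiates} $f$ if, for almost every $y$, $\av_Ef\to f(y)$ as the diameter of $E$ tends to zero with $y\in E\in\BB$. The upper limit of these averages is denoted by $\overline D_\BB f(y)$. As is customary, $\phi_\BB(u)=u$ for $0\le u\le1$.

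If $\Psi\colon[0,\infty)\to[0,\infty)$ is non-decreasing and $\Psi(0)=0$, then $\Psi(L)$ is the class of integrable functions $f$ with $\int\Psi(|f|)<\infty$. Lorentz spaces are denoted by $L_{p,q}$. We put $\log_3u=\log\log\log(u+100)$.

\begin{definition}
A continuous increasing function $\phi\colon[0,\infty)\to[0,\infty)$ is \emph{admissible} if $\phi(u)=u$ on $[0,1]$, the quotient $\phi(2u)/\phi(u)$ is bounded, and $\phi(u)/(u\log u)$ is non-decreasing for large $u$. We set $\lambda(u)=\phi(u)/u$.
\end{definition}

The main examples are given, for $u\ge1$, by $u\log^\kappa(eu)$ with $\kappa\ge1$ and by $u^p$ with $p>1$. From Section~\ref{sec:random} on, $C$ and $c$ denote positive constants which depend only on $d$ and on a fixed admissible $\phi$. Thus $cu\log(eu)\le\phi(u)\le Cu^C$ for $u\ge1$.

Cubes have sides parallel to the axes, and dyadic cubes are half-open. The side of a cube $R$ is $\ell(R)$, and $3R$ is its concentric triple. We put $U=[0,1)^d$, and $\Vert\cdot\Vert$ is the maximum norm. We use the Hardy--Littlewood theorem in the following form: if $g\ge0$, the union of any family of cubes $R$ with $\av_Rg>t$ has measure at most $C\Vert g\Vert_1/t$.

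\section{Galbs and differentiation of integrals}\label{sec:galb}
\noindent
For $p>1$ the space $L_{p,\infty}$ is normable, so its galb is $\ell_1$. For $p=1$ one has only the inequality of Stein and Weiss (see \cite{SW,Kalton}),
\begin{equation}\label{eq:galb}
\Big\Vert\sum_{k\ge1}|g_k|\Big\Vert_{1,\infty}\le C\sum_{k\ge1}\log(k+1)\Vert g_k\Vert_{1,\infty}.
\end{equation}
The logarithm is necessary. Let $\langle x\rangle_D$ be the representative in $\{1,\dots,D\}$ of an integer $x$ modulo $D$. With respect to counting measure on $\{1,\dots,D\}$, the functions
\begin{equation}\label{eq:harmonic}
x\mapsto\frac1{\langle x-k\rangle_D},\quad k=1,\dots,D,
\end{equation}
have quasi-norm one, while their sum is the constant $1+1/2+\dots+1/D$, whose quasi-norm exceeds $D\log D$. These functions will be built into our basis.

The next result is known: part (i) is due to Sj\"olin and Soria \cite{SS}, and part (ii) is classical. We include the proof to show where the galb enters.

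\begin{proposition}\label{prop:positive}
Let $\BB$ be a basis with $\phi_\BB\le C\phi$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $\phi(u)=u\log^\kappa(eu)$ for $u\ge1$, then $\BB$ differentiates $(\phi\cdot\log_3)(L)$.
\item If $\phi(u)=u^p$ for $u\ge1$, where $p>1$, then $\BB$ differentiates $L_{p,1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $0\le g\le1$. Given finitely many sets of $\BB$, there is a subset $A$ of their union such that $\chi_A$ and $g$ have the same integral over each atom into which they divide that union. Hence
\begin{equation}\label{eq:bounded}
|\{M_\BB g>1/u\}|\le C\phi(u)\Vert g\Vert_1,\quad u>1.
\end{equation}
Approximation by uniformly bounded continuous functions shows that $\BB$ differentiates bounded functions. It therefore suffices to take $f\ge0$ supported in a cube $\Omega$, and to prove that $M_\BB(f\chi_{\{f>t\}})\to0$ in measure on $\Omega$ as $t\to\infty$. All quasi-norms below are taken over $\Omega$, on which the constants may depend.

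In case (i), \eqref{eq:bounded} gives $\Vert M_\BB g\Vert_{1,\infty}\le C\Vert g\Vert_1\log^\kappa(e+1/\Vert g\Vert_1)$. If $t_k=2^{2^k}$ and $f_k=f\chi_{\{t_{k-1}<f\le t_k\}}$, then
\[
\Vert M_\BB f_k\Vert_{1,\infty}\le C2^{k\kappa}(\Vert f_k\Vert_1+1/t_k).
\]
So $\sum_k\log(k+1)\Vert M_\BB f_k\Vert_{1,\infty}<\infty$, and we apply \eqref{eq:galb} to the tails of the series. In case (ii) we take $t_k=2^k$. Then $\Vert M_\BB f_k\Vert_{p,\infty}\le C2^k|\{f>2^{k-1}\}|^{1/p}$, and these numbers are summable.
\end{proof}

\section{Sets with almost independent homothetic copies}\label{sec:random}

\subsection{Boxes of homotheties}
For homotheties $h$ and $h'$ put
\[
\Delta(h,h')=\frac{\max\{\Vert z_h-z_{h'}\Vert,|r_h-r_{h'}|\}}{\max\{r_h,r_{h'}\}}.
\]

\begin{definition}
Let $\sigma\le1$ be a power of two. A \emph{$\sigma$-box} $P$ is the set of all $h$ such that $(z_h,r_h)$ lies in a given dyadic cube of side $\sigma2^s$ contained in $\RR^d\times[2^s,2^{s+1})$, where $s\in\ZZ$. If $(z,r)$ is the lower corner of that cube, the \emph{frame} of $P$ is $R_P=z+[0,3\cdot2^s]^d$. The \emph{color} of $P$ is the list of the parities of $s$ and of the $d+1$ coordinates of $(z,r)/(\sigma2^s)$.
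\end{definition}

There are $2^{d+2}$ colors. If $h\in P$, then $hU\subseteq R_P$ and $\ell(R_P)/3\le r_h\le\ell(R_P)$.

\begin{lemma}\label{lem:boxes}
Let $h$ and $h'$ be homotheties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If they lie in one $\sigma$-box, then $\Vert h^{-1}y-h'^{-1}y\Vert\le2\sigma$ for $y\in hU$.
\item If they lie in different $\sigma$-boxes of one color, then $\Delta(h,h')\ge\sigma/2$.
\item If $\Delta(h,h')\ge\sigma/2$ and $\delta>0$, then
\[
|\{y\in hU\cap h'U\colon\Vert h^{-1}y-h'^{-1}y\Vert\le\delta\}|\le\frac{8\delta}{\sigma}\min\{r_h,r_{h'}\}^d.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (ii) follows from the definitions. If $y=h(v)$, then
\[
h'^{-1}y-h^{-1}y=\big(z_h-z_{h'}+(r_h-r_{h'})v\big)/r_{h'},
\]
which gives (i). For (iii) we may assume that $r_h\le r_{h'}$ and $\delta<\sigma/4$. If $r_{h'}-r_h\ge\sigma r_{h'}/4$, the first coordinate of $v\in U$ is confined to an interval of length $8\delta/\sigma$. Otherwise $\Vert z_h-z_{h'}\Vert\ge\sigma r_{h'}/2$, and the set is empty.
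\end{proof}

\subsection{One random set}
Let $b$ be a power of two. We call the dyadic cubes of side $b^{-3}$ \emph{cells}. Let $W\subseteq U$ be a union of cells, and let $H$ be a finite family of homotheties. A \emph{pattern} is a partition of a subset of $H$ into classes. The pattern $\pi(y)$ at a point $y$ is the partition of $\{h\in H\colon h^{-1}y\in U\}$ according to the cell that contains $h^{-1}y$. The \emph{bits} at $y$ are
\[
\xi(y)=(\chi_W(h^{-1}y))_{h\in H}.
\]
Given $0<\theta\le1$ and a pattern $\pi$, let $\EE_\pi$ be the expectation with respect to the following random element of $\{0,1\}^H$. Each class receives, independently, the common value $1$ with probability $\theta$ and $0$ otherwise. The members of no class receive $0$.

\begin{lemma}\label{lem:random}
Let $0<\theta\le1$, $T\in\NN$ and $\varepsilon>0$. For every sufficiently large $b$ there is a union of cells $W\subseteq U$ with the following property. If $J$ is a cube, $\#H\le T$, $b^{-2}\le\ell(J)/r_h\le1$ for all $h\in H$, and $\Phi$ takes values in $[0,1]$, then
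\[
\Big|\frac1{|J|}\int_J\big(\Phi(\pi(y),\xi(y))-\EE_{\pi(y)}\Phi(\pi(y),\cdot)\big)\,dy\Big|\le\varepsilon.
\]
\end{lemma}

\begin{proof}
We may assume that $J=U$ and that the maps $h^{-1}$ are enumerated as $g_1,\dots,g_t$, $t\le T$. Their ratios lie in $[b^{-2},1]$. We may ignore those with $g_iU\cap U=\emptyset$, so the translation parts lie in $[-1,1]^d$. The number of pairs $(\pi,\xi)$ is bounded in terms of $T$. Hence, after decreasing $\varepsilon$, it suffices to treat the indicator functions $\Phi$ of single pairs.

Rounding the parameters of $g_i$ to multiples of $b^{-4}$ moves $g_i(y)$ by at most $2b^{-4}$. This changes the cell of $g_i(y)$ only on a subset of $U$ of measure at most $C/b$. So it suffices to obtain the bound $\varepsilon/2$ for the rounded tuples, whose number is at most a fixed power of $b$.

Put each cell of $U$ in $W$ independently with probability $\theta$. For a fixed tuple and a fixed $\Phi$, the integral has mean zero. Altering one cell $\Omega$ changes it by at most $c_\Omega=\sum_i|U\cap g_i^{-1}\Omega|$. We have $c_\Omega\le T/b$ and $\sum_\Omega c_\Omega\le T$. By the bounded differences inequality \cite{McD}, the integral exceeds $\varepsilon/2$ in modulus with probability at most
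\[
2\exp\Big(-\frac{\varepsilon^2}{2\sum_\Omega c_\Omega^2}\Big)\le2\exp\Big(-\frac{\varepsilon^2b}{2T^2}\Big).
\]
A union bound finishes the proof.
\end{proof}

\subsection{A sequence of random sets}\label{ss:sequence}
Suppose that we are given numbers $\theta_j\in(0,1]$ and a non-decreasing sequence of integers $T_j\ge1/\theta_j$, $j\ge1$. Put
\[
\varepsilon_j=2^{-j}\exp\big(-2(T_1+\dots+T_j)\big).
\]
Starting from $b_0=1$, choose powers of two $b_j$ and sets $W_j$ such that Lemma~\ref{lem:random} holds for $(\theta_j,T_j,\varepsilon_j/2)$ and
\begin{equation}\label{eq:growth}
b_j\ge8d\,b_{j-1}^3\,\varepsilon_j^{-2}.
\end{equation}
In particular,
\begin{equation}\label{eq:small}
8b_j^{-2}\le2^{-j}e^{-8T_j}.
\end{equation}
The cells of side $b_j^{-3}$ are called \emph{$j$-cells}. With $e_1$ the first coordinate vector, we also put
\[
\widetilde W_j=U\setminus\{y\colon y\notin W_j,\ y+b_j^{-3}e_1\in W_j\}\supseteq W_j.
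\]
Of two $j$-cells of $U$ which are adjacent in the first direction, at least one lies in $\widetilde W_j$. Consequently,
\begin{equation}\label{eq:half}
|J\cap\widetilde W_j|\ge|J|/2\quad\text{for every dyadic cube $J\subseteq U$ that meets $W_j$.}
\end{equation}

\begin{lemma}\label{lem:measure}
Let $Z\subseteq U$ be a union of dyadic cubes of side $b_j^{-2}$, and let $I$ be a finite set of integers $i\ge j$. Then
\[
\frac{|Z|}4\prod_{i\in I}\theta_i\le\Big|Z\cap\bigcap_{i\in I}W_i\Big|\le3|Z|\prod_{i\in I}\theta_i,
\]
and $|Z\cap\bigcap_{i\in I}\widetilde W_i|\le3|Z|\prod_{i\in I}(\theta_i+(1-\theta_i)^2)$.
\end{lemma}

\begin{proof}
Let $J\subseteq U$ be a dyadic cube of side $b_i^{-2}$. By Lemma~\ref{lem:random}, applied to the identity, the density of $W_i$ in $J$ differs from $\theta_i$ by at most $\varepsilon_i\le2^{-i}\theta_i$. Applied to the identity and one translation, it shows that the density of $\widetilde W_i$ is at most
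\[
1-\theta_i(1-\theta_i)+\varepsilon_i/2+1/b_i\le\theta_i+(1-\theta_i)^2+\varepsilon_i.
\]
The set $Z$ and the sets with index less than $i$ are unions of such cubes $J$. We conclude by induction, since $\prod_i(1-2^{-i})\ge1/4$ and $\prod_i(1+2^{-i})\le3$.
\end{proof}

The next lemma allows us to \emph{integrate out} the indices one at a time, starting with the largest.

\begin{lemma}\label{lem:step}
Let $R$ be a cube. For $i\le j$, let $H_i$ consist of at most $T_i$ homotheties with $r_h\ge\ell(R)/3$, and suppose that $r_h\le b_j\ell(R)$ for $h\in H_j$. Let $\pi_j(y)$ and $\xi_j(y)$ be the pattern and the bits defined by $H_j$ and $W_j$. Suppose that $\Phi(y,\pi,\xi)\in[0,M]$ depends on $y$ only through the $i$-cells of the points $h^{-1}y$ with $i<j$ and $h\in H_i$. Then
\[
\int_R\Phi(y,\pi_j(y),\xi_j(y))\,dy\le\int_R\max_\pi\EE_\pi\Phi(y,\pi,\cdot)\,dy+\varepsilon_jM|R|.
\]
\end{lemma}

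\begin{proof}
Divide $R$ into cubes $J$ of side $\ell(R)/b_j$. For $i<j$ and $h\in H_i$, at most $4db_i^3$ hyperplanes of the image under $h$ of the grid of $i$-cells meet $R$. By \eqref{eq:growth}, the proportion of cubes $J$ whose interior meets one of all these hyperplanes is at most $\varepsilon_j/2$. Inside any other $J$, the function $\Phi$ does not depend on its first variable, and Lemma~\ref{lem:random} applies.
\end{proof}

\section{The basis}\label{sec:basis}
\noindent
Fix an admissible $\phi$. The basis is generated by a sequence of \emph{blocks}, each consisting of finitely many sets.

\subsection{The parameters of a block}
Let $L$ be a large power of two, and let $D\in\{1,L\}$. Define $a_1<\dots<a_L$ by
\[
a_1=L^{8L},\qquad\lambda(a_{k+1})=L^2\lambda(a_k).
\]
Let $m$ be the least power of $2^d$ with $m\ge L\lambda(a_L)$; it is a multiple of $L$. For $1\le k\le L$ and $1\le x\le m$ put
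\[
\alpha_k=\frac m{D\phi(a_k)},\qquad\beta_{k,x}=\frac{D\lambda(a_k)}{m\langle x-k\rangle_D}.
\]
We have $m\le2^dL^{2L-1}\lambda(a_1)$. So, for large $L$,
\begin{equation}\label{eq:param}
a_{k+1}\ge2a_k,\quad m\le a_1^C,\quad\alpha_k\le\frac1{L\sqrt{a_k}},\quad\beta_{k,x}\le1.
\end{equation}
The functions \eqref{eq:harmonic} appear through the identity
\begin{equation}\label{eq:product}
a_k\alpha_k\beta_{k,x}=\frac1{\langle x-k\rangle_D}.
\end{equation}
We will also use that, for $t>0$,
\begin{equation}\label{eq:weak}
\#\{x\colon\beta_{k,x}>t\}\le\frac{\lambda(a_k)}t,\qquad\sum_{x=1}^m\beta_{k,x}\le L\lambda(a_k).
\end{equation}
Put $\omega=1-1/m$, and let $n$ be the least integer with $\omega^n\le1/m$. Then $\omega^n\ge1/(2m)$ and $n\le1+m\log m$. Finally, choose an integer $T$ larger than all the numbers
\begin{equation}\label{eq:T}
e^m,\quad(3^dm+1)(2m)^n,\quad L(m+1)\log a_L,\quad1/\alpha_k,\quad1/\beta_{k,x}.
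\end{equation}

\subsection{The sets}
Take blocks $\nu=1,2,\dots$, with $D=L$ for even $\nu$ and $D=1$ for odd $\nu$. The first value of $L$ is sufficiently large in terms of $d$ and $\phi$. Each later value of $L$ exceeds the square of the preceding value of $T$.

Distribute the positive integers into consecutive intervals, one for each block, and put $T_j=T$ on the interval of a block. That interval consists of the following, in this order:
\begin{itemize}[leftmargin=*]
\item $m$ intervals $I_1,\dots,I_m$ of $n$ indices each, on which $\theta_j=\omega$;
\item $L$ indices $j(k)$, with $\theta_{j(k)}=\alpha_k$;
\item $Lm$ indices $j(k,x)$, with $\theta_{j(k,x)}=\beta_{k,x}$.
\end{itemize}
Let $b_j$ and $W_j$ be as in Section~\ref{ss:sequence}. For each block put $Q=[0,m^{-1/d})^d$ and
\[
B_x=\bigcap_{j\in I_x}W_j,\qquad G_k=Q\cap W_{j(k)},\qquad S_{k,x}=G_k\cap W_{j(k,x)}.
\]
We call $B_x$ a \emph{body} and $S_x=\bigcup_kS_{k,x}$ its \emph{satellite}.

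\begin{definition}
Let $E_x$ be the interior of $B_x\cup S_x$. We denote by $\BB$ the basis consisting of all homothetic copies of the sets $E_x$ of all blocks.
\end{definition}

All these sets are finite unions of cubes, up to boundaries. Put $\widetilde B_x=\bigcap_{j\in I_x}\widetilde W_j$. Lemma~\ref{lem:measure} and \eqref{eq:product} give
\begin{equation}\label{eq:bodies}
\frac1{8m}\le|B_x|\le\frac3m,\quad|\widetilde B_x|\le\frac Cm,\quad|B_x\cap B_{x'}|\le\frac3{m^2}\quad(x\ne x'),
\end{equation}
and
\begin{equation}\label{eq:sats}
|G_k|\le\frac{3\alpha_k}m=\frac3{D\phi(a_k)},\quad a_k|S_{k,x}|\ge\frac1{4m\langle x-k\rangle_D},\quad|S_x|\le\frac6{ma_1}.
\end{equation}

\section{The halo of the bodies}\label{sec:bodies}
\noindent
We first consider copies of a single body which are close to each other. The symbols $m$, $n$, $\omega$, $T$ and $Q$ always refer to the block of the body under discussion.

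\begin{lemma}\label{lem:cluster}
Let $B$ be a body with indices $j_0+1,\dots,j_0+n$. Let $H$ be a nonempty finite subset of a $b_{j_0+1}^{-1}$-box with frame $R$. There is a positive measure $\mu$ on $H$, supported on at most $(2m)^n$ points, with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The number $\rho=\omega^n\mu(H)$ satisfies $c/m\le\rho\le1$, and
\[
\Big|\bigcup_{h\in H}h(B\cup Q)\Big|\le C\rho|R|.
\]
\item For $h$ in the support of $\mu$, the numbers
\[
s_j(h)=\omega^{j_0+n-j}\mu\{h'\colon\Delta(h,h')<1/(2b_j)\},\quad j_0<j\le j_0+n,
\]
satisfy $\sum_js_j(h)\le m$ and $s_j(h)\le2$. In particular, $\mu(h)\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the tree whose nodes of depth $i$, $0\le i\le n$, are the $b_{j_0+i+1}^{-1}$-boxes that meet $H$. Write $|v|$ for the depth of a node $v$, and pick $h_v\in H\cap v$. Call a node \emph{full} if it has more than $2m$ children. Let $\Tt$ be a subtree obtained by retaining exactly $2m$ children of each full node and all children of the other nodes. On each branch of $\Tt$, the first node which is full or has depth $n$ is called \emph{terminal}.

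Declare each node of $\Tt$ other than the root \emph{open} with probability $\omega$, independently. A node is \emph{alive} if all nodes on its path from the root, the root excepted, are open. Let $V\ge\omega^n$ be the probability that some leaf is alive, and let $V'$ be the probability that some terminal node is alive. Conditionally on a full node being alive, some leaf below it is alive with probability at least $1-(1-\omega^n)^{2m}\ge1/2$. Hence $V'\le2V$.

\smallskip\noindent\emph{The measure of the union.}
Let $v\in\Tt$ have depth $i\ge1$, and put $j=j_0+i$. The points $y\in R$ for which $h_v^{-1}y$ is within $2/b_{j+1}$ of the boundary of a $j$-cell occupy a proportion at most $Cb_j^3/b_{j+1}$ of $R$. By \eqref{eq:growth} and \eqref{eq:T}, the union of these sets over all $v$ has measure at most $C|R|/m$.

Let $h\in H$, and let $y\in hB$ lie outside this union. The boxes that contain $h$ form a path in $\Tt$ as far as a terminal node. By Lemma~\ref{lem:boxes}(i), every node $v$ of that path other than the root satisfies
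\begin{equation}\label{eq:open}
h_v^{-1}y\in W_{j_0+|v|}.
\end{equation}
Thus some terminal node is \emph{alive at $y$}, when \eqref{eq:open} is taken as the definition of being open.

Put $V'(v)=1$ for terminal nodes. For their proper ancestors put $V'(v)=1-\prod_w(1-\omega V'(w))$, where $w$ runs over the children of $v$. The value at the root is $V'$. Define
\[
\Phi_i(y)=1-\prod_v(1-V'(v)),
\]
where $v$ runs over the nodes alive at $y$ which either are terminal with $|v|\le i$, or have depth $i$ and are proper ancestors of terminal nodes. Then $\Phi_0=V'$, and $\Phi_n$ indicates that some terminal node is alive. For $t_1,\dots,t_l\in[0,1]$ we have, by induction on $l$,
\[
1-\omega+\omega\prod_k(1-t_k)\ge\prod_k(1-\omega t_k).
\]
Hence, whatever the pattern, averaging $\Phi_i$ over the bits of index $j_0+i$ gives at most $\Phi_{i-1}$. By Lemma~\ref{lem:step}, $\av_R\Phi_n\le V'+\sum_{j>j_0}\varepsilon_j\le V'+1/m$.

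By Lemma~\ref{lem:boxes}(i), all the sets $hQ$ lie in $h'(3Q)$ for any fixed $h'\in H$. Altogether,
\begin{equation}\label{eq:union}
\Big|\bigcup_{h\in H}h(B\cup Q)\Big|\le CV|R|.
\end{equation}

\smallskip\noindent\emph{The weights.}
Return to the random model and order the leaves of $\Tt$ lexicographically. Let $\mu_0(t)$ be the probability that $t$ is the first leaf alive, and regard this mass as placed at $h_t$. The total mass is $V$. Let $t\wedge t'$ be the last common ancestor of two leaves. If $t'\le t$, the event that $t'$ is the first leaf alive does not depend on the nodes of the path to $t$ below $t\wedge t'$. Therefore
\[
\omega^n=\sum_{t'\le t}\mu_0(t')\omega^{n-|t\wedge t'|}.
\]
Since $\omega^{-l}=1+m^{-1}\sum_{i=1}^l\omega^{-i}$, it follows that
\[
V^2+\frac1m\sum_{i=1}^n\omega^{-i}\sum_{|v|=i}\mu_0(v)^2=\sum_{t,t'}\mu_0(t)\mu_0(t')\omega^{-|t\wedge t'|}\le2V.
\]
Let $K_i(h)=\{h'\in H\colon\Delta(h,h')<1/(2b_{j_0+i})\}$. If $h'\in K_i(h)$, the boxes of depth $i-1$ that contain $h$ and $h'$ are equal or adjacent. Hence
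\begin{align*}
\sum_h\mu_0(h)\,\frac1m\sum_{i=1}^n\omega^{-i}\mu_0(K_i(h))
&\le\frac{3^{d+1}}m\sum_{i=1}^n\omega^{-i}\sum_{|v|=i-1}\mu_0(v)^2\\
&\le4\cdot3^{d+1}V.
\end{align*}
Put $C_0=8\cdot3^{d+1}$. Remove the points $h$ with $m^{-1}\sum_i\omega^{-i}\mu_0(K_i(h))>C_0$; they carry at most half of the mass. Let $\mu$ be the remaining measure multiplied by $\omega^{-n}/C_0$. Then $V/(2C_0)\le\rho\le1$, so (i) follows from \eqref{eq:union}.

By construction $\sum_js_j(h)\le m$. As the sets $K_i(h)$ decrease, this gives $(\omega^{-i}-1)\omega^n\mu(K_i(h))\le1$. Adding the inequality $\omega^n\mu(K_i(h))\le1$, we get $s_{j_0+i}(h)\le2$.
\end{proof}

To compare copies of different sizes, say that an index $j$ of a body $B$ is \emph{fine} for $h$, relative to a cube $R$, if $r_h\le b_j\ell(R)$. The fine indices form a final segment of the indices of $B$.

\begin{lemma}\label{lem:regular}
Suppose that $hB$ meets $R$ and $r_h\ge\ell(R)/3$. If $B$ has $l$ fine indices, then $|h\widetilde B\cap3R|\ge c\,\omega^l|R|$.
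\end{lemma}

\begin{proof}
Put $s=\ell(R)/r_h\le3$. Pick $v\in B\cap h^{-1}R$, and a dyadic cube $J\ni v$ with $s/6<\ell(J)\le s/3$. Then $J\subseteq U$ and $hJ\subseteq3R$.

If all indices are fine, put $Z=J$. Otherwise let $j$ be the last index of $B$ which is not fine, and put $Z=J\cap\widetilde W_j$. For the earlier indices $i$ of $B$ we have $s<1/b_j\le b_i^{-3}$, so $J\subseteq W_i$. By \eqref{eq:half}, $|Z|\ge|J|/2$. If $i$ is a fine index, then $\ell(J)>1/(6b_i)$, and $Z$ is a union of dyadic cubes of side $b_i^{-2}$. Lemma~\ref{lem:measure} now gives $|\widetilde B\cap J|\ge\omega^l|J|/8$.
\end{proof}

\begin{proposition}\label{prop:bodies}
Let $u>1$ and $|A|<\infty$. Consider finitely many pairs $(h,B)$, where each $B$ is a body of some block with $T\ge u$, and $|A\cap hB|>|hB|/(2u)$. Then the union of the sets $h(B\cup Q)$ has measure at most $Cu\log(eu)|A|$.
\end{proposition}

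\begin{proof}
Group the pairs into \emph{clusters} according to the body $B$ and to the box, as in Lemma~\ref{lem:cluster}, that contains $h$. We may assume that all these boxes have the same color. A cluster has a frame $R$, a measure $\mu$ and a number $\rho$. We associate with it the function
\[
\Gamma=\frac1m\chi_R+\sum_h\mu(h)\chi_{h\widetilde B}.
\]
By \eqref{eq:bodies}, $\int\Gamma\le C\rho|R|$.

\smallskip\noindent\emph{Selection.}
Examine the clusters in order of non-increasing size of their frames. Select a cluster if the sum of the functions $\Gamma$ of those selected before it has average at most $1$ over $3R$. Number the selected clusters $1,2,\dots$ in this order, and put $\Sigma=\sum_i\rho_i|R_i|$. The Hardy--Littlewood theorem controls the frames of the rejected clusters, and Lemma~\ref{lem:cluster}(i) controls the selected ones. So the union in the statement has measure at most $C\Sigma$.

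From now on we only consider pairs $\tau=(h,B)$ of positive mass $\mu(\tau)$ in selected clusters. An earlier frame that meets $R_i$ covers at least the proportion $3^{-d}$ of $3R_i$. So at most $3^dm$ of those frames come from any given block. By \eqref{eq:T},
\begin{equation}\label{eq:count}
\parbox{0.8\textwidth}{each block has at most $T$ pairs in the clusters $i'\le i$ whose frames meet $R_i$.}
\end{equation}

\smallskip\noindent\emph{Removal of accidental coincidences.}
Call a pattern of index $j$ \emph{tame} if $\Delta(h,h')<1/(2b_j)$ whenever $h$ and $h'$ are in the same class. For a body $B$, let $\Nt_B$ be the set of points at which the pattern of all homotheties paired with $B$ fails to be tame for some index of $B$. By Lemma~\ref{lem:boxes}(iii), \eqref{eq:small} and \eqref{eq:count},
\[
|\Nt_B|\le T^2e^{-8T}\sum_i|R_i|,
\]
where the sum is over the selected clusters with body $B$. Also, \eqref{eq:count} shows that $\sum_h\mu(h,B)\chi_{hB}\le2T$ everywhere. Put
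\[
F_i=\sum_{(h,B)\text{ in cluster }i}\mu(h,B)\chi_{hB\setminus\Nt_B},\qquad F=\sum_iF_i.
\]
Before removing $\Nt_B$, cluster $i$ contributes at least $c\rho_i|R_i|/u$ to $\int_AF$, and $\rho_i/u\ge c/T^2$. The removal costs at most $2T^3e^{-8T}|R_i|$ per cluster. Since every $T$ is large,
\begin{equation}\label{eq:lower}
\int_AF\ge c\,\Sigma/u.
\end{equation}

\smallskip\noindent\textbf{Claim.} If $\tau_0=(h_0,B_0)$ is in cluster $i$, and $m_0$ is the parameter $m$ of its block, then
\[
\int_{h_0B_0\setminus\Nt_{B_0}}\exp\big((F_1+\dots+F_i)/6\big)\le C|R_i|/m_0.
\]

\noindent\emph{Proof of the claim.} Put $R=R_i$. Below, $\tau=(h,B)$ runs over the pairs of the clusters $1,\dots,i$ such that $hB$ meets $R$. Each satisfies $r_h\ge\ell(R)/3$. Let $l(\tau)$ be its number of fine indices relative to $R$. For the pairs of cluster $i$ all indices are fine, and $\rho_i\le1$. For the others we use Lemma~\ref{lem:regular} and the selection rule. This gives
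\begin{equation}\label{eq:local}
\sum_\tau\mu(\tau)\omega^{l(\tau)}\le C.
\end{equation}
Let $H_j$ consist of the homotheties of the pairs that have $j$ as a fine index. Each index belongs to at most one body, so $\#H_j\le T_j$ by \eqref{eq:count}. Let $\xi'_j(h)$ be the bit of $h\in H_j$ if the pattern of $H_j$ is tame, and $0$ otherwise. For $j\ge0$ define
\begin{gather*}
Z_j(\tau)=\prod_{k\le j}\xi'_k(h)\prod_{k>j}\omega e^{s_k(h)/m},\\
\Phi_j=Z_j(\tau_0)\exp\Big(\frac16\sum_\tau\mu(\tau)Z_j(\tau)\Big),
\end{gather*}
where the products run over the fine indices $k$ of $\tau$. For large $j$, $\Phi_j$ dominates the integrand of the claim on its domain of integration.

We check that averaging $\Phi_j$ over the bits of index $j$ gives at most $\Phi_{j-1}$, for every pattern. This is clear if the pattern is not tame, so assume that it is. For $h\in H_j$ write
\[
Z_j(\tau)=\xi'_j(h)Y(\tau),\qquad Z_{j-1}(\tau)=\omega e^{s_j(h)/m}Y(\tau).
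\]
In the notation of Lemma~\ref{lem:cluster}, $Y(\tau)\le e\,\omega^{j_0+n-j}$. By Lemma~\ref{lem:boxes}(ii), each class lies within one cluster. Hence the sum $S=\frac16\sum\mu(\tau)Y(\tau)$ over a class satisfies
\[
S\le\tfrac e6s_j(h)\le\min\{1,s_j(h)\}
\]
for every $h$ in the class. Let $\xi$ be the common bit of the class. Since $e^t\le1+t+t^2$ for $|t|\le1$, and $\xi$ has variance $\omega/m$,
\[
\EE e^{\xi S}\le\exp\big(\omega S(1+S/m)\big)\le\exp\Big(\frac16\sum\mu(\tau)Z_{j-1}(\tau)\Big),
\]
the sum being over the class. If $j$ is an index of $B_0$ and the class contains $h_0$, we use instead
\[
\EE\xi e^{\xi S}=\omega e^{S/m}e^{\omega S}\le\omega e^{s_j(h_0)/m}\exp\Big(\frac16\sum\mu(\tau)Z_{j-1}(\tau)\Big).
\]
The members of $H_j$ in no class have $Z_j=0$. Multiplying over the classes proves the assertion.

By \eqref{eq:local}, $\Phi_0\le C/m_0$. At most $T_1+\dots+T_j$ pairs have a fine index $k\le j$, and each contributes less than $1$ to the exponent in $\Phi_j$. The other pairs contribute at most $C$ in total. Moreover, $Z_j(\tau_0)\le e/m_0$ if $j$ precedes the indices of $B_0$, and $Z_j(\tau_0)\le e\le eT_j/m_0$ otherwise. Thus $\varepsilon_j\sup\Phi_j\le C2^{-j}/m_0$. Integrating out the indices by Lemma~\ref{lem:step} proves the claim.

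\smallskip
By telescoping and the claim,
\[
\int(e^{F/6}-1)\le\frac16\sum_i\int F_i\,e^{(F_1+\dots+F_i)/6}\le C\Sigma.
\]
Hence $\int_AF\le t|A|+Ce^{-t/12}\Sigma$ for all $t\ge1$. Taking for $t$ a large multiple of $\log(eu)$ and using \eqref{eq:lower}, we obtain $\Sigma\le Cu\log(eu)|A|$.
\end{proof}

\section{The halo of the satellites}\label{sec:sat}
\noindent
Fix a block. Let $j_*$ be the first of its indices that follows those of the bodies. In this section a \emph{box} means a $b_{j_*}^{-1}$-box. For each box $P$ choose $h_P\in P$, and let $Q_P$ be the closure of $h_P(3Q)$. The set $B_x\cup Q$ is a union of $(j_*-1)$-cells. So Lemma~\ref{lem:boxes}(i) and \eqref{eq:growth} give
\begin{equation}\label{eq:shadow}
\bigcup_{h\in P}hQ\subseteq Q_P,\qquad\Big|\bigcup_{h\in P}hE_x\Big|\le\frac{C|R_P|}m.
\end{equation}

\begin{definition}
An \emph{item} is a pair $(P,X)$, where $P$ is a box and $X$ is a nonempty subset of $\{1,\dots,m\}$. Its \emph{weight} is $\#X/m$, and its \emph{shadow} is the union of the sets $hE_x$ with $h\in P$ and $x\in X$.
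\end{definition}

\begin{lemma}\label{lem:select}
From any finite set of items of weight at least $\rho_0$ one can select a sequence of distinct items $(P_i,X_i)$ with the following properties. We write $\rho_i$ for their weights, $R_i=R_{P_i}$, $Q_i=Q_{P_i}$ and $\Sigma=\sum_i\rho_i|R_i|$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The union of the shadows of all the given items has measure at most $C\Sigma$.
\item Each $R_i$ meets at most $1/\rho_0$ of the frames $R_{i'}$ with $i'<i$.
\item If $i'\le i$, $Q_{i'}$ meets $R_i$ and $h\in P_{i'}$, then $\ell(R_i)/3\le r_h\le m\ell(R_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Examine the items in order of non-increasing size of their frames. Reject an item with frame $R$ if the weights of the already selected items whose frames meet $R$ add up to more than $1$, or if $R\subseteq3Q_i$ for an already selected item. Select it otherwise.

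In the first case $\av_{3R}\sum_i\rho_i\chi_{R_i}>3^{-d}$. For the second case, note that $|3Q_i|\le C|R_i|/m\le C\rho_i|R_i|$. So (i) follows from the Hardy--Littlewood theorem and \eqref{eq:shadow}. Part (ii) is immediate. In (iii) only the upper bound for $i'<i$ needs comment. As $R_i$ meets $Q_{i'}$ and is not contained in $3Q_{i'}$, we have $\ell(R_i)>\ell(Q_{i'})\ge r_h/m$.
\end{proof}

\begin{lemma}\label{lem:exp}
Let $(P_i,X_i)$ be as in Lemma~\ref{lem:select}. Suppose that all the boxes have one color, and let $h_i\in P_i$. Assume one of the following.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $X_i=\{x_i\}$, $\rho_0=1/m$, and $F_i=\sum_k(\chi_{h_iS_{k,x_i}}-2\beta_{k,x_i}\chi_{h_iG_k})$.
\item The boxes are distinct, $\rho_0=1/L$, and $F_i=\frac12(\log a_k)\chi_{h_iG_k}$ for a fixed $k$.
\end{enumerate}
Then $F=\sum_iF_i$ satisfies, for every measurable $A$ and every $t>0$,
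\[
\int_AF\le t|A|+(Cme^{-t}+e^{-T})\Sigma.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:select}(ii) and \eqref{eq:T}, $F\le T$. In case (a), attach to each index $j(k,x)$ the family $\{h_i\colon x_i=x\}$. In case (b), attach all the $h_i$ to the index $j(k)$. The members of each family lie in distinct boxes. Let $\Nt$ be the set of points at which one of the resulting patterns has a class with more than one element. By Lemma~\ref{lem:boxes}(ii), (iii) and \eqref{eq:small},
\[
|\Nt|\le me^{-8T}\sum_i|R_i|\le m^2e^{-8T}\Sigma.
\]
So $\int_{A\cap\Nt}F\le e^{-T}\Sigma$.

Fix $i$, and let $I$ be the set of those $i'\le i$ for which $h_{i'}Q$ meets $R_i$. Then $\#I\le1+1/\rho_0$. We claim that
\begin{equation}\label{eq:satexp}
\int_{R_i\setminus\Nt}\exp\Big(\sum_{i'\in I}F_{i'}\Big)\le C|R_i|.
\end{equation}
Restrict the above families to $I$, and replace their bits by zero whenever the pattern has a class with more than one element. This does not alter the integrand outside $\Nt$. By Lemma~\ref{lem:select}(iii), we may apply Lemma~\ref{lem:step} on $R_i$. All functions involved are bounded by $e^T$, so the errors add up to at most $1$.

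In case (a) we integrate out the indices $j(k,x)$, from the last to the first. The functions $\chi_{h_{i'}G_k}$ are determined by cells of the earlier indices $j(k)$. A bit $\xi$ of mean at most $\beta$ satisfies $\EE e^{\xi-2\beta}\le1$, so the final bound is $2|R_i|$. In case (b) we use $G_k\subseteq W_{j(k)}$ and integrate out the index $j(k)$. By \eqref{eq:param}, the expectation is at most $(1+\alpha_k\sqrt{a_k})^{L+1}\le e^2$. This proves \eqref{eq:satexp}.

If $F(y)>0$ and $i$ is the last index with $y\in h_iQ$, then $F(y)$ is the exponent in \eqref{eq:satexp}. Hence $\int_{\{F>0\}\setminus\Nt}e^F\le C\sum_i|R_i|\le Cm\Sigma$. We finish by using $F\le t+e^{F-t}$.
\end{proof}

We can now estimate the halo function. The point is that, for a characteristic function and a given level, one of the $L$ functions $\beta_{k,\cdot}$ outweighs all the others. So the logarithm in \eqref{eq:galb} does not appear.

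\begin{theorem}\label{thm:halo}
The basis $\BB$ satisfies $\phi_\BB\le C\phi$.
\end{theorem}

\begin{proof}
Let $u>1$ and $0<|A|<\infty$. As the sets of $\BB$ are open, it suffices to bound the measure of a finite union of sets $hE_x$ with $|A\cap hE_x|>|hE_x|/u$.

For a set from a block with $T<u$ we have $m\le\log u$. By \eqref{eq:bodies}, $A$ has density greater than $1/(8u\log u)$ in $hU$. The Hardy--Littlewood theorem takes care of all these sets. Among the others, Proposition~\ref{prop:bodies} takes care of those with $|A\cap hB_x|>|hB_x|/(2u)$. The remaining sets satisfy
\begin{equation}\label{eq:remaining}
|A\cap hS_x|>|hB_x|/(2u).
\end{equation}
By \eqref{eq:bodies} and \eqref{eq:s.} below, which restates the last bound in \eqref{eq:sats},
\begin{equation}\label{eq:s.}
|S_x|/|B_x|\le48/a_1,
\end{equation}
their blocks satisfy $a_1/96<u\le T$. Owing to the growth of the parameters, there is at most one such block. We fix it. Then $u$ is large, and $m\le u^C$ by \eqref{eq:param}.

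We may assume that the boxes of all remaining homotheties have one color. For a box $P$ put $\zeta_P=3^{-d}|R_P|/(64mu)$. If $h\in P$, then \eqref{eq:remaining} gives $\sum_k|A\cap hS_{k,x}|>4\zeta_P$. So at least one of the following holds:
\begin{gather}
\sum_k\big(|A\cap hS_{k,x}|-2\beta_{k,x}|A\cap hG_k|\big)>2\zeta_P,\label{eq:excess}\\
\sum_k\beta_{k,x}|A\cap hG_k|>\zeta_P.\label{eq:mainterm}
\end{gather}

\smallskip\noindent\emph{The sets that satisfy \eqref{eq:excess}.}
Apply Lemma~\ref{lem:select} to the corresponding items $(P,\{x\})$. For each selected item choose $h_i$ satisfying \eqref{eq:excess}. Lemma~\ref{lem:exp}(a) gives
\[
c\,\Sigma/u\le t|A|+(Cme^{-t}+e^{-T})\Sigma.
\]
Take for $t$ a large multiple of $\log u$. Since $m\le u^C$, $u\le T$ and $T$ is large, the last term can be absorbed. We get $\Sigma\le Cu(\log u)|A|\le C\phi(u)|A|$.

\smallskip\noindent\emph{The sets that satisfy \eqref{eq:mainterm}.}
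For each box $P$ that occurs, let $w_k(P)$ be the maximum of $|A\cap hG_k|$ over the finitely many $h\in P$ under consideration. Put
\[
X(P)=\Big\{x\colon\sum_k\beta_{k,x}w_k(P)>\zeta_P\Big\}.
\]
This set is a nonempty union of residue classes modulo $D$. So the item $(P,X(P))$ has weight at least $1/L$. Apply Lemma~\ref{lem:select} to these items, with $\rho_0=1/L$.

By \eqref{eq:product} and \eqref{eq:sats}, $\beta_{k,x}w_k(P)\le3|R_P|/(ma_k)$. Hence there is a constant $C_1\ge1$ such that the terms with $a_k>C_1u$ add up to at most $\zeta_P/2$. If all terms are of this kind, there are no items. Otherwise let $k_0$ be the largest $k$ with $a_k\le C_1u$. For $x\in X(P)$, either the term with $k=k_0$ or the sum of those with $k<k_0$ exceeds $\zeta_P/4$. The two estimates in \eqref{eq:weak} give
\[
\rho_i|R_i|\le Cu\Big(\lambda(a_{k_0})w_{k_0}(P_i)+L\sum_{k<k_0}\lambda(a_k)w_k(P_i)\Big).
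\]
No point lies in more than $L+1$ selected frames, so $\sum_iw_k(P_i)\le(L+1)|A|$. Moreover, $L(L+1)\sum_{k<k_0}\lambda(a_k)\le4\lambda(a_{k_0})$.

Choose $h_i\in P_i$ attaining $w_{k_0}(P_i)$, and apply Lemma~\ref{lem:exp}(b). We obtain
\[
\Sigma\le Cu\lambda(a_{k_0})\Big(|A|+\frac{t|A|+(Cme^{-t}+e^{-T})\Sigma}{\log a_{k_0}}\Big).
\]
Here $u\lambda(a_{k_0})\le um\le\min\{u^C,T^2\}$. So we may again take for $t$ a large multiple of $\log u$ and absorb the term containing $\Sigma$. As $\phi$ is admissible and $a_{k_0}\le C_1u$,
\[
\Sigma\le Cu\,\frac{\lambda(a_{k_0})}{\log a_{k_0}}\log(C_1u)\,|A|\le Cu\lambda(C_1u)|A|\le C\phi(u)|A|.
\]
In both cases Lemma~\ref{lem:select}(i) completes the proof.
\end{proof}

\section{The failure of the halo conjecture}\label{sec:main}
\noindent
Unlike a characteristic function, a function that takes many values can give the same weight to all the functions $\beta_{k,\cdot}$. Their sum then has the size dictated by the galb.

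\begin{theorem}\label{thm:main}
Let $d\ge1$ and let $\phi$ be admissible. There is a homothety invariant basis $\BB$ in $\RR^d$ with $\phi_\BB\le C\phi$ such that each of the following classes contains a function $f\ge0$, supported in $U$, with
\[
\overline D_\BB f(y)=\infty\quad\text{for almost every }y\in U.
\]
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The class $\phi(L)$.
\item Any class $\Psi(L)$ with $\Psi(u)=o(\phi(u)\log_3u)$ as $u\to\infty$, in the case when $\phi(u)=u\log^\kappa(eu)$ for $u\ge1$, with $\kappa\ge1$.
\item The class $\bigcap_{q>1}L_{p,q}$, in the case when $\phi(u)=u^p$ for $u\ge1$, with $p>1$.
\end{enumerate}
\end{theorem}

\begin{proof}
We take the basis of Section~\ref{sec:basis}; its halo function was estimated in Theorem~\ref{thm:halo}. For block $\nu$ put
\[
\gamma=\frac LD\sum_{i=1}^D\frac1i,\qquad f_\nu=\frac1\gamma\sum_{k=1}^La_k\chi_{G_k},\qquad\Omega_\nu=\bigcup_{x=1}^mE_x.
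\]
By \eqref{eq:bodies} and \eqref{eq:sats}, for every $x$,
\begin{equation}\label{eq:average}
\av_{E_x}f_\nu\ge\frac{cm}\gamma\sum_ka_k|S_{k,x}|\ge\frac c\gamma\sum_{k=1}^L\frac1{\langle x-k\rangle_D}=c.
\end{equation}
The function $\sum_x\chi_{B_x}$ has integral at least $1/8$, and its square has integral at most $6$. By the Cauchy--Schwarz inequality, $|\Omega_\nu|\ge1/384$.

Let $(\nu_i)$ be any increasing sequence of blocks. For powers of two $N_1<N_2<\cdots$, put $\Theta_i(y)=N_iy$ modulo $\ZZ^d$. These maps preserve the measure on $U$. If the $N_i$ increase fast enough, the sets $\Theta_i^{-1}(\Omega_{\nu_i})$ are independent, since each is a finite union of dyadic cubes up to a null set. Define
\begin{equation}\label{eq:f}
f=\sup_i\,i\,(f_{\nu_i}\circ\Theta_i)\quad\text{on }U,
\end{equation}
and $f=0$ elsewhere. By the Borel--Cantelli lemma, almost every $y\in U$ lies in $\Theta_i^{-1}(\Omega_{\nu_i})$ for infinitely many $i$. For each such $i$, \eqref{eq:average} provides a set $E\in\BB$ that contains $y$, has diameter at most $\sqrt d/N_i$, and satisfies $\av_Ef\ge ci$. It remains to choose $(\nu_i)$ so that $f$ lies in the required class.

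At a point where $k$ is the largest index with $y\in G_k$, we have $f_\nu(y)\le2a_k/\gamma$. For even $\nu$ we have $D=L$ and $\log L\le\gamma\le L$. Hence \eqref{eq:sats} gives, for non-decreasing $\Psi$ with $\Psi(0)=0$ and fixed $t>0$,
\begin{equation}\label{eq:modular}
\int\Psi(tf_\nu)\le3\max_{1\le k\le L}\frac{\Psi(2ta_k/\gamma)}{\phi(a_k)}.
\end{equation}
As $\nu\to\infty$, both $\gamma$ and $a_1/\gamma$ tend to infinity. So eventually $\phi(2ta_k/\gamma)\le(2t/\gamma)\phi(a_k)$. Thus \eqref{eq:modular} tends to zero when $\Psi=\phi$.

In case (ii), $\log^\kappa(ea_L)=L^{2L-2}\log^\kappa(ea_1)$, whence
\[
\log_3a_L\le C\log L\le C\gamma.
\]
So \eqref{eq:modular} tends to zero in this case too. In cases (i) and (ii) we choose even blocks $\nu_i$ with $\int(\Psi+\phi)(if_{\nu_i})\le2^{-i}$. Then \eqref{eq:f} is integrable and belongs to $\Psi(L)$.

In case (iii) we let $\nu_i$ run over all odd blocks, for which $D=1$ and $\gamma=L$. We have $|\{Lf_\nu>s\}|\le3\sum_{2a_k>s}a_k^{-p}$, and this sum is at most twice its first term. Therefore, for $1<q<\infty$,
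\[
\int_0^\infty s^{q-1}|\{Lf_\nu>s\}|^{q/p}\,ds\le C_q\sum_{k=1}^L\int_0^{2a_k}s^{q-1}a_k^{-q}\,ds\le C_qL.
\]
That is, $\Vert f_\nu\Vert_{p,q}\le C_qL^{1/q-1}$. Since $L\ge2^\nu$, the series $\sum_ii\Vert f_{\nu_i}\Vert_{p,q}$ converges. As $L_{p,q}$ is normable, $f\in L_{p,q}$ for every $q>1$.
\end{proof}

\begin{corollary}
The halo conjecture is false in $\RR^d$ for every $d\ge1$. Moreover, neither the factor $\log_3$ nor the second Lorentz index in Proposition~\ref{prop:positive} can be improved.
\end{corollary}

\begin{proof}
The basis of Theorem~\ref{thm:main} has a finite halo function, so it is a density basis. Since $\phi_\BB\le C\phi$, the function in part (i) belongs to $\phi_\BB(L)$, and $\BB$ does not differentiate it. The second assertion is the content of parts (ii) and (iii).
\end{proof}

\begin{remark}
The halo function of the union of two bases is at most the sum of their halo functions. So we may also require invariance under $y\mapsto-y$. If $d\ge2$, we may take $\kappa=d-1$ and add to $\BB$ all open rectangles with sides parallel to the axes. The resulting halo function has exactly the order $u\log^{d-1}u$ at infinity, like that of the rectangles alone. Yet the enlarged basis does not differentiate $L\log^{d-1}L$.
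\end{remark}

The porosity of the bodies is essential to the construction, and Proposition~\ref{prop:bodies} is the reason why $\phi$ is required to grow at least like $u\log u$. We leave the following two questions open.

\begin{question}
Does the halo conjecture hold for bases of convex sets?
\end{question}

\begin{question}
Does it hold for bases with $\phi_\BB(u)=o(u\log u)$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AB} J.~L. Ansorena and G.~Bello, \emph{Toward an optimal theory of integration for quasi-Banach-space-valued functions}, arXiv preprint, 2021.

\bibitem{Antonov} N.~Yu. Antonov, \emph{Convergence of Fourier series}, East J. Approx. \textbf{2} (1996), 187--196.

\bibitem{Arias} J.~Arias-de-Reyna, \emph{Pointwise convergence of Fourier series}, J. London Math. Soc. (2) \textbf{65} (2002), 139--153.

\bibitem{BK} M.~Bateman and N.~H. Katz, \emph{Kakeya sets in Cantor directions}, Math. Res. Lett. \textbf{15} (2008), 73--81.

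\bibitem{BPP} I.~Benjamini, R.~Pemantle, and Y.~Peres, \emph{Martin capacity for Markov chains}, Ann. Probab. \textbf{23} (1995), 1332--1346.

\bibitem{BH} O.~Beznosova and P.~Hagelstein, \emph{Continuity of halo functions associated to homothecy invariant density bases}, Colloq. Math. \textbf{134} (2014), 235--243.

\bibitem{BF} H.~Busemann and W.~Feller, \emph{Zur Differentiation der Lebesgueschen Integrale}, Fund. Math. \textbf{22} (1934), 226--256.

\bibitem{CF} A.~C\'ordoba and R.~Fefferman, \emph{A geometric proof of the strong maximal theorem}, Ann. of Math. (2) \textbf{102} (1975), 95--100.

\bibitem{Guzman} M.~de Guzm\'an, \emph{Differentiation of integrals in $\RR^n$}, Lecture Notes in Math., vol.~481, Springer, 1975.

\bibitem{HS} P.~Hagelstein and A.~Stokolos, \emph{Tauberian conditions for geometric maximal operators}, Trans. Amer. Math. Soc. \textbf{361} (2009), 3031--3040.

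\bibitem{Hayes} C.~A. Hayes, \emph{A condition of halo type for the differentiation of classes of integrals}, Canad. J. Math. \textbf{18} (1966), 1015--1023.

\bibitem{JMZ} B.~Jessen, J.~Marcinkiewicz, and A.~Zygmund, \emph{Note on the differentiability of multiple integrals}, Fund. Math. \textbf{25} (1935), 217--234.

\bibitem{Kalton} N.~J. Kalton, \emph{Convexity, type and the three space problem}, Studia Math. \textbf{69} (1981), 247--287.

\bibitem{LP} I.~\L aba and M.~Pramanik, \emph{Maximal operators and differentiation theorems for sparse sets}, Duke Math. J. \textbf{158} (2011), 347--411.

\bibitem{Lyons} R.~Lyons, \emph{Random walks, capacity and percolation on trees}, Ann. Probab. \textbf{20} (1992), 2043--2088.

\bibitem{McD} C.~McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics 1989, London Math. Soc. Lecture Note Ser., vol.~141, Cambridge Univ. Press, 1989, 148--188.

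\bibitem{Sjogren} P.~Sj\"ogren, \emph{Translation-invariant operators on weak $L^1$}, J. Funct. Anal. \textbf{89} (1990), 410--427.

\bibitem{SS} P.~Sj\"olin and F.~Soria, \emph{Remarks on a theorem by N.~Yu.~Antonov}, Studia Math. \textbf{158} (2003), 79--97.

\bibitem{Soria} F.~Soria, \emph{Note on differentiation of integrals and the halo conjecture}, Studia Math. \textbf{81} (1985), 29--36.

\bibitem{SW} E.~M. Stein and N.~J. Weiss, \emph{On the convergence of Poisson integrals}, Trans. Amer. Math. Soc. \textbf{140} (1969), 35--54.

\bibitem{Turpin} P.~Turpin, \emph{Convexit\'es dans les espaces vectoriels topologiques g\'en\'eraux}, Dissertationes Math. \textbf{131} (1976).

\end{thebibliography}

\end{document}
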